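\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}

\title{Absolutely Continuous Spectrum over Arbitrary Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every free ergodic flow is isomorphic to a bounded stationary potential whose Schr\"odinger operator has purely absolutely continuous spectrum on $(0,\infty)$, and we prove the analogous statement for Jacobi matrices. Thus absolutely continuous spectrum is compatible with mixing, with positive entropy, and with exponential decay of correlations. The proof places one soliton at each point of a separating cross-section.
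\end{abstract}

\maketitle

\section{Introduction}

Let $\R \acts X$ be a Borel flow on a standard Borel space and let $f : X \to \R$ be a bounded Borel function. Each $x \in X$ gives a potential $V_x(t) = f(t\cdot x)$ and an operator
\[H_x = -\frac{d^2}{dt^2} + V_x\]
on $L^2(\R)$. If the flow preserves an ergodic probability measure, $(H_x)$ is an \emph{ergodic Schr\"odinger operator}. Call $f$ \emph{separating} if $x \mapsto V_x$ is injective. In that case the stationary process $V$ is isomorphic to the flow itself, and not just to a factor of it.

Absolutely continuous spectrum is known to constrain the potential strongly. Kotani~\cite{kotani84} showed that it forces the past of $V$ to determine its future. In the discrete setting it forces an ergodic potential with finitely many values to be periodic~\cite{kotani89}; see also Remling~\cite{remling}. The Kotani--Last conjecture predicted that it always forces almost periodicity. This was disproved by Avila~\cite{avila}, who found weakly mixing examples, and by Volberg and Yuditskii~\cite{vy} for Jacobi matrices. Further counterexamples appear in~\cite{dy,yz}. These works leave open the underlying problem: which dynamical systems can generate an operator with absolutely continuous spectrum? To my knowledge, all previous examples have zero entropy and none is known to be mixing.

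We solve this problem for continuum Schr\"odinger operators and for Jacobi matrices. Up to isomorphism, there is no restriction at all.

\begin{theorem}\label{thm:main}
For every free Borel flow $\R \acts X$ and every $\epsilon>0$, there is a separating Borel function $f : X \to [-\epsilon,0]$ such that, for all $x \in X$ and $E>0$, all solutions of $-y''+V_xy=Ey$ are bounded. In particular, every $H_x$ has purely absolutely continuous spectrum of multiplicity two on $(0,\infty)$.
\end{theorem}

\begin{theorem}\label{thm:jacobi}
For every aperiodic Borel automorphism $T$ of a standard Borel space $X$ and every $\epsilon>0$, there is a Borel function $a : X \to [1,1+\epsilon]$ such that $x \mapsto (a(T^nx))_{n\in\Z}$ is injective and every Jacobi matrix
\[(\mathcal{J}_xy)_n = a(T^nx)y_{n+1}+a(T^{n-1}x)y_{n-1}\]
has purely absolutely continuous spectrum of multiplicity two on $(-2,2)$.
\end{theorem}

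No points are discarded in these statements, so they apply to all invariant measures at once.

\begin{corollary}\label{cor:main}
Every free ergodic probability measure-preserving flow, for instance a Bernoulli flow of any entropy or a horocycle flow, is isomorphic to a bounded ergodic potential with purely absolutely continuous spectrum on $(0,\infty)$. There is also a non-constant mixing potential with this spectral property for which $\operatorname{Cov}(V(0),V(t))$ decays exponentially in $|t|$.
\end{corollary}

The strategy comes from Duckworth and Slutsky~\cite{ds}. They embed actions of $\mathbb{C}^d$ into the space of entire functions by choosing a cross-section whose pattern of visits identifies each point, and then constructing a function whose critical set is that cross-section. We make such a cross-section the set of wells of a potential. The holomorphic approximation theorem used in~\cite{ds} is replaced by the following result. Let $\mathcal{P}(L,\Lambda)$ be the compact space of discrete subsets of $\R$ that are unbounded in both directions and have all gaps in $[L,\Lambda L]$, with the topology of local convergence.

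\begin{theorem}\label{thm:wells}
For every $\Lambda\ge1$ there is $C$ such that, for all sufficiently large $L$, there is a continuous, injective, translation-equivariant map $P \mapsto V_P$ from $\mathcal{P}(L,\Lambda)$ to $C(\R)$ with the following properties. We have $V_P\le0$ and
\[\sup_t\Bigl|V_P(t)+2\sum_{p\in P}\sech^2(t-p)\Bigr|\le Ce^{-L/5},\]
and for every $E>0$ all solutions of $-y''+V_Py=Ey$ are bounded.
\end{theorem}

The potentials $V_P$ are limits of the reflectionless potentials of Kay and Moses~\cite{km}, so they belong to the class studied by Marchenko~\cite{marchenko} and Kotani~\cite{kotani08}. It is well known that a fixed number of distant solitons with distinct eigenvalues can be superposed; see, e.g.,~\cite{kv}. Here the number is unbounded and all the eigenvalues lie near $-1$, so the phase shifts in the explicit formulas are not under control. We instead use the description of multisolitons by interacting particles, due to Ruijsenaars and Schneider~\cite{rs,ruijsenaars}. A well occurs when a particle crosses the origin. The new step is to prescribe all crossing times, with estimates independent of the number of particles.

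Section~\ref{sec:cross} provides the cross-sections, and Section~\ref{sec:solitons} derives the classical soliton identities that we need. Crossing times are prescribed in Section~\ref{sec:crossing}. The results above are deduced in Section~\ref{sec:proofs}.

\section{Separating Cross-Sections}\label{sec:cross}

For a free Borel flow $\R\acts X$ and a Borel set $\mathcal{D}\subseteq X$, put
\[P(x)=\{t\in\R : t\cdot x\in\mathcal{D}\},\qquad\text{so that } P(t\cdot x)=P(x)-t.\]
Following~\cite{ds}, a cross-section $\mathcal{D}$ is \emph{separating} if $x\mapsto P(x)$ is injective. The next lemma is the first construction of~\cite[Sec.~2]{ds}, with control of the gaps added.

\begin{lemma}\label{lem:cross}
For every free Borel flow and every $\ell>0$, there is a separating Borel cross-section such that $P(x)\in\mathcal{P}(\ell,2)$ for all $x$.
\end{lemma}

\begin{proof}
By~\cite{slutsky}, for any two rationally independent positive numbers there is a Borel cross-section $\mathcal{C}$, bi-infinite in every orbit, each of whose gaps equals one of these numbers. Choose both numbers in $[2.9\ell,3\ell]$. Fix a Borel injection $\omega:\mathcal{C}\to[\ell,1.1\ell]$ and let $\mathcal{D}=\mathcal{C}\cup\{\omega(c)\cdot c : c\in\mathcal{C}\}$. The gap of $\mathcal{D}$ following $c\in\mathcal{C}$ equals $\omega(c)$, and all other gaps lie in $[1.8\ell,2\ell]$. Hence $P(x)$ reveals a time $t$ with $t\cdot x\in\mathcal{C}$, together with $\omega(t\cdot x)$. These determine $x$.
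\end{proof}

Duckworth and Slutsky refine this construction so that all return times lie in a countable group, which makes their approximations Borel. Our potentials depend continuously on $P$, so the basic version suffices.

\section{Multisolitons and Particles}\label{sec:solitons}

The two lemmas of this section are classical in substance; see \cite{km,date} for the first and \cite{rs,ruijsenaars} for the second. We prove them in the form needed later.

A \emph{triple} $(K,Q,v)$ consists of two real symmetric positive definite matrices and a real vector such that
\begin{equation}\label{eq:rank}
KQ+QK=vv^{T}.
\end{equation}
Put $\psi=(I+Q)^{-1}v$. If $\varphi$ is a real function on the spectrum of $K$, then
\[Q(t)=e^{-t\varphi(K)}Qe^{-t\varphi(K)},\qquad v(t)=e^{-t\varphi(K)}v\]
define a triple $(K,Q(t),v(t))$ for every $t$. We call this the \emph{$\varphi$-flow}.

\begin{lemma}\label{lem:solutions}
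\begin{enumerate}
\item Along the flow with $\varphi(z)=z$, put $V(t)=-4\langle K\psi(t),\psi(t)\rangle$. For every $k>0$, the equation $-y''+Vy=k^2y$ has a solution with $|y|\le1$ and $\operatorname{Im}(\bar yy')=k$.
\item Let $\alpha>\norm{K}$. Along the flow with $\varphi(z)=\frac12\log\frac{\alpha+z}{\alpha-z}$, put
\[g_n=1+2\langle K(\alpha^2-K^2)^{-1}\psi(n),\psi(n)\rangle.\]
For every $\theta\in(0,\pi/2)$, the equation $y_{n+1}+y_{n-1}=2g_n^{-1}\cos\theta\;y_n$ has a solution with $|y_n|\le1$ and $\operatorname{Im}(\bar y_ny_{n+1})=\sin\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis in which $K=\diag(\lambda_i)$. Then $Q_{il}=v_iv_l/(\lambda_i+\lambda_l)$. Since $Q$ is invertible, the $\lambda_i$ are distinct and the $v_i$ are non-zero. Consider rational functions $R(\zeta)=r_0-\sum_ir_iv_i/(\zeta+\lambda_i)$ subject to
\begin{equation}\label{eq:res}
\Res_{-\lambda_i}R=-v_i^2R(\lambda_i)\quad\text{for all } i.
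\end{equation}
This condition says that $(I+Q)r=r_0v$. Its solutions are therefore the multiples of
\[F(\zeta)=1-\langle(\zeta+K)^{-1}v,\psi\rangle.\]
We have $F(\lambda_i)=\psi_i/v_i$. Comparing residues and values at infinity gives
\begin{equation}\label{eq:prod}
F(\zeta)F(-\zeta)=1+2\langle K(\zeta^2-K^2)^{-1}\psi,\psi\rangle.
\end{equation}
In particular, $|F(\zeta)|\le1$ for imaginary $\zeta$.

(1) Let $y=e^{-\zeta t}F(t,\zeta)$, and let primes denote $t$-derivatives. Condition~\eqref{eq:res} becomes $\Res_{-\lambda_i}y=-v_i(0)^2y(\lambda_i)$. This relation does not involve $t$, so it also holds for $y''-\zeta^2y$. Thus the function $e^{\zeta t}(y''-\zeta^2y)=F''-2\zeta F'$ satisfies~\eqref{eq:res}. It tends to $2\langle v,\psi\rangle'$ as $\zeta\to\infty$, so it equals $2\langle v,\psi\rangle'F$. Differentiating $(I+Q)\psi=v$ gives $(I+Q)\psi'=(Q-I)K\psi$, and hence
\[\langle v,\psi\rangle'=-\langle(I+Q)\psi,K\psi\rangle+\langle(Q-I)\psi,K\psi\rangle=-2\langle K\psi,\psi\rangle.\]
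Therefore $y''-\zeta^2y=Vy$. Take $\zeta=-ik$. The Wronskian is found by letting $t\to+\infty$, where $F\to1$ and $F'\to0$.

(2) Write $F_n$ for $F$ at time $n$, and put $\tau_n=\det(I+Q(n))$. Since
\[v_i(n+1)^2=\frac{\alpha-\lambda_i}{\alpha+\lambda_i}\,v_i(n)^2,\]
both $(\alpha-\zeta)F_{n+1}$ and $(\alpha+\zeta)F_{n-1}$ obey~\eqref{eq:res} at time $n$. Their sum is bounded at infinity, so
\[(\alpha-\zeta)F_{n+1}+(\alpha+\zeta)F_{n-1}=c_nF_n\]
for a constant $c_n$. By~\eqref{eq:rank}, $(\zeta+K)+(\zeta-K)Q=(I+Q)(\zeta+K)-vv^T$. Taking determinants,
\[\det\bigl(I+(\zeta+K)^{-1}(\zeta-K)Q\bigr)=\det(I+Q)F(\zeta).\]
This gives $F_n(\pm\alpha)=\tau_{n\pm1}/\tau_n$, and so $g_n=\tau_{n+1}\tau_{n-1}/\tau_n^2$ by~\eqref{eq:prod}. Setting $\zeta=\alpha$ in the recurrence yields $c_n=2\alpha/g_n$. Now take $\zeta=-i\alpha\tan\theta$ and $y_n=e^{in\theta}F_n(\zeta)$. The Wronskian is again computed as $n\to+\infty$.
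\end{proof}

Let $J\subset\Z$ be a finite interval. A \emph{state} is a family $(q_j,\kappa_j)_{j\in J}$ with $q_j$ strictly decreasing in $j$ and $\kappa_j>0$. To a state we attach
\[K_{jk}=\sqrt{\kappa_j\kappa_k}\,\sech(q_j-q_k),\qquad Q=\diag(e^{-2q_j}),\qquad v_j=\sqrt{2\kappa_j}\,e^{-q_j}.\]
These satisfy~\eqref{eq:rank}, and $\sqrt2\,\psi$ is the vector
\[\xi_j=\sqrt{\kappa_j}\,\sech q_j.\]

\begin{lemma}\label{lem:particles}
Suppose that the matrix $K$ of a state is positive definite. After a smooth time-dependent orthogonal change of basis, the $\varphi$-flow of its triple consists of the triples of states $(q(t),\kappa(t))$, $t\in\R$. Their matrices $K(t)$ are conjugate to $K$, and
\begin{equation}\label{eq:ode}
q_j'=\varphi(K(t))_{jj},\qquad \kappa_j'=2\sum_{k\ne j}K(t)_{jk}\,\varphi(K(t))_{jk}\coth(q_j-q_k).
\end{equation}
For each eigenvalue $\lambda$ of $K$ there are unit vectors $p(t)$ with $K(t)p=\lambda p$ and
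\[p_j'=\sum_{k\ne j}\varphi(K(t))_{jk}\coth(q_j-q_k)\,p_k.\]
\end{lemma}

\begin{proof}
In an orthonormal eigenbasis of $Q(t)$, with eigenvalues $D_j$, equation~\eqref{eq:rank} reads $K_{jk}=v_jv_k/(D_j+D_k)$. If two of the $D_j$ were equal, a principal $2\times2$ minor of $K$ would vanish. So the eigenvalues stay simple, and $Q(t)=ODO^T$ with $O(t)$ smooth and orthogonal, $O(0)=I$, and $D=\diag(e^{-2q_j(t)})$. Put $K(t)=O^TKO$ and $\kappa_j(t)=K(t)_{jj}>0$. The entries of $O^Tv(t)$ have squares $2\kappa_jD_j$, so they remain positive. Thus $(K(t),D,O^Tv(t))$ is the triple of $(q(t),\kappa(t))$.

Let $\Omega=O^TO'$ and $\Phi=\varphi(K(t))$. Then $D'+\Omega D-D\Omega=-(\Phi D+D\Phi)$. The diagonal entries give $q_j'=\Phi_{jj}$, and the others give $\Omega_{jk}=-\Phi_{jk}\coth(q_j-q_k)$. The equation for $\kappa_j$ is the diagonal of $K(t)'=K(t)\Omega-\Omega K(t)$. Finally, $p(t)=O^Tp(0)$ satisfies $p'=-\Omega p$.
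\end{proof}

\section{Prescribed Crossing Times}\label{sec:crossing}

Fix $\Lambda\ge1$ and functions $\varphi,\chi$ that are holomorphic near the disc $|z-1|\le1/2$ and real on the real axis, with $\varphi(1)=1$ and $\chi(1)>0$. The letter $C$ and the symbol $O(\cdot)$ refer to constants that depend only on $\Lambda,\varphi,\chi$. We take $L$ large in terms of these, and put
\[\eta=e^{-L/5},\qquad\delta=e^{-L/4}.\]
Let $J$ be a finite interval or $\Z$. A \emph{schedule} is a sequence $s=(s_j)_{j\in J}$ with $L\le s_{j+1}-s_j\le\Lambda L$. We seek a solution of~\eqref{eq:ode} with
\begin{equation}\label{eq:data}
q_j(s_j)=0,\qquad\kappa_j(s_j)=1\qquad(j\in J).
\end{equation}
Each particle receives its initial condition at a different time. We first solve this problem for a cut-off system, and then show that the cut-off is never reached.

For arbitrary real sequences $q,\kappa$, let $\tilde\kappa_j$ be the point of $[1-\delta,1+\delta]$ nearest to $\kappa_j$. Put $d_{jj}=0$ and
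\[d_{jk}=-d_{kj}=\max\{q_j-q_k,\ L(k-j)/5\}\quad\text{for } j<k.\]
Let $\tilde K_{jk}=\sqrt{\tilde\kappa_j\tilde\kappa_k}\,\sech d_{jk}$. The \emph{cut-off system} is
\begin{equation}\label{eq:cut}
q_j'=\varphi(\tilde K)_{jj},\qquad\kappa_j'=G_j:=2\sum_{k\ne j}\tilde K_{jk}\,\varphi(\tilde K)_{jk}\coth d_{jk}.
\end{equation}
It agrees with~\eqref{eq:ode} as long as
\begin{equation}\label{eq:inactive}
|\kappa_j-1|\le\delta\quad\text{and}\quad q_j-q_{j+1}\ge L/5\quad\text{for all } j.
\end{equation}

A \emph{weight} is a positive sequence $w$ with $w_k\le e^{(\Lambda+1)|j-k|}w_j$ for all $j,k$. Define
\[\norm{M}_*=\sup_j\sum_ke^{(\Lambda+1)|j-k|}|M_{jk}|,\qquad\norm{M}_w=\sup_j\frac1{w_j}\sum_k|M_{jk}|.\]
The first norm is submultiplicative, and $\norm{M_1MM_2}_w\le\norm{M_1}_*\norm{M}_w\norm{M_2}_*$. Functions of $\tilde K$ are defined by their power series about $1$.

\begin{lemma}\label{lem:field}
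Let $\gamma$ be $\varphi$ or $\chi$. Then $\norm{\gamma(\tilde K)-\gamma(1)I}_*\le C\eta$ and $|G_j|\le C\eta^2$. Suppose that $w$ is a weight and that a second pair $(\hat q,\hat\kappa)$, with cut-off matrix $\hat K$, satisfies $|q_j-\hat q_j|\le Aw_j$ and $|\kappa_j-\hat\kappa_j|\le Bw_j$ for all $j$. Then
\[\norm{\gamma(\tilde K)-\gamma(\hat K)}_w\le C(B+\eta A),\qquad|G_j-\hat G_j|\le C\eta(A+B)w_j.\]
\end{lemma}

\begin{proof}
For $j\ne k$, the quantities $\tilde K_{jk}$ and $\tilde K_{jk}\coth d_{jk}$ are $O(\eta^{|j-k|})$. So are their Lipschitz constants as functions of $(q_j,q_k,\kappa_j,\kappa_k)$. On the diagonal, $|\tilde K_{jj}-1|\le\eta$, and $\tilde K_{jj}$ is a $1$-Lipschitz function of $\kappa_j$. Summing geometric series gives $\norm{\tilde K-I}_*\le C\eta$ and $\norm{\tilde K-\hat K}_w\le C(B+\eta A)$. By telescoping,
\[\norm{(\tilde K-I)^n-(\hat K-I)^n}_w\le n(C\eta)^{n-1}\norm{\tilde K-\hat K}_w,\]
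and the claims about $\gamma$ follow. Each term of $G_j$ is a constant times the product of $\tilde K_{jk}\coth d_{jk}$ and an off-diagonal entry of $\varphi(\tilde K)$. This gives the bound on $G_j$. Varying one factor at a time gives the bound on $G_j-\hat G_j$.
\end{proof}

\begin{lemma}\label{lem:contraction}
For every schedule, the cut-off system~\eqref{eq:cut} has a unique solution on $\R$ satisfying~\eqref{eq:data}. It obeys
\begin{equation}\label{eq:drift}
|q_j(t)-(t-s_j)|\le C\eta|t-s_j|,\qquad|\kappa_j(t)-1|\le C\eta^2|t-s_j|.
\end{equation}
Each $q_j(t)$ and $\kappa_j(t)$ depends continuously on $(s,L)$ when $J$ is finite. When $J=\Z$, they are the limits of the corresponding values for the restrictions of $s$ to $[-n,n]$.
\end{lemma}

\begin{proof}
The problem is equivalent to the integral equations
\[q_j(t)=\int_{s_j}^t\varphi(\tilde K)_{jj},\qquad\kappa_j(t)=1+\int_{s_j}^tG_j.\]
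By Lemma~\ref{lem:field}, any solution satisfies~\eqref{eq:drift}. Put $w_j(t)=e^{|t-s_j|/L}$. This is a weight for each $t$, and $|\int_{s_j}^tw_j|\le Lw_j(t)$. Consider the Banach space of families of continuous functions with the norm
\[\sup_{j,t}\frac{|q_j(t)|}{w_j(t)}+L^2\sup_{j,t}\frac{|\kappa_j(t)|}{w_j(t)}.\]
The right-hand sides of the integral equations map this space into itself. If the two suprema for a difference of arguments are $A$ and $B$, then those for the difference of images are at most $CL(B+\eta A)$ and $CL\eta(A+B)$. The Lipschitz constant of the map is thus at most $C/L+CL^3\eta<1$. This proves existence and uniqueness.

For the last two claims, note that the solutions in question are locally bounded and equicontinuous for each $j$. Extend finite matrices by the identity. Since $|\tilde K_{jk}|\le C\eta^{|j-k|}$, the quantities $\varphi(\tilde K)_{jj}$ and $G_j$ pass to entrywise limits by dominated convergence. So every subsequential limit solves the limiting integral equations, and uniqueness applies.
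\end{proof}

\begin{lemma}\label{lem:inactive}
The solution in Lemma~\ref{lem:contraction} satisfies~\eqref{eq:inactive} at all times. If $J$ is finite, it is the $\varphi$-flow of a state with $\norm{K-I}\le\delta$, in the operator norm.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:contraction}, it suffices to treat finite $J$. Call $(s,L)$ \emph{good} if the solution at time $0$ is a state whose matrix $K$, without cut-off, satisfies $\norm{K-I}\le\delta$.

Suppose that $(s,L)$ is good, and run the $\varphi$-flow from this state. By Lemma~\ref{lem:particles}, $\norm{K(t)-I}\le\delta$ for all $t$. Hence $|\kappa_j-1|\le\delta$ and $\sech(q_j-q_{j+1})\le2\delta$, which gives~\eqref{eq:inactive}. The flow therefore solves~\eqref{eq:cut}. That system is Lipschitz, so the flow coincides with our solution. It remains to show that every $(s,L)$ is good.

We first claim that a good pair satisfies the stronger bound $\norm{K-I}\le\delta/2$. Let $\lambda$ be an eigenvalue of $K$, and take $p(t)$ from Lemma~\ref{lem:particles}. Put
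\[m=\max_j|p_j(s_j)|,\qquad m'=\sup_{j,t}|p_j(t)|e^{-|t-s_j|/L}\in(0,1].\]
Integrating the equation for $p_j$ from $s_j$ and using Lemma~\ref{lem:field}, we get $m'\le m+CL\eta m'$. Thus $0<m'\le2m$. Choose $j$ with $|p_j(s_j)|=m$. At time $s_j$ we have $K_{jj}=1$ and $q_j=0$, while $|q_k|\ge L|j-k|/2$ by~\eqref{eq:drift}. The $j$th row of $K(s_j)p=\lambda p$ now gives
\[|\lambda-1|\,m\le\sum_{k\ne j}Ce^{-L|j-k|/2}\cdot2m\,e^{\Lambda|j-k|}\le Ce^{-L/2}m.\]
For large $L$ this proves the claim.

Now consider the pairs $(\sigma s,\sigma L)$ for $\sigma\ge1$, with $\eta$ and $\delta$ computed from $\sigma L$. The set of $\sigma$ giving a good pair is closed, by continuity and~\eqref{eq:inactive}. It is open in $[1,\infty)$ by the claim. It also contains all large $\sigma$. Indeed, as $\sigma\to\infty$ with $J$ and $s$ fixed, \eqref{eq:drift} gives
\[q_j(0)=-\sigma s_j+o(1),\qquad|\kappa_j(0)-1|\le C\eta^2\sigma|s_j|=o(\delta),\]
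so all entries of $K-I$ are $o(\delta)$. By connectedness, $\sigma=1$ gives a good pair.
\end{proof}

From now on we write $K(t)$ for $\tilde K$ along the solution. For a schedule $s$, define
\[u_s(t)=\langle\chi(K(t))\xi(t),\xi(t)\rangle.\]
By~\eqref{eq:drift} and~\eqref{eq:inactive},
\begin{equation}\label{eq:xi}
0<\xi_j(t)\le Ce^{-|t-s_j|/2}.
\end{equation}
So the series converges and $u_s$ is continuous. When $J=\Z$, it is the bounded pointwise limit of the functions attached to the finite restrictions of $s$. By uniqueness, $u_s$ then depends only on the set $P=\{s_j\}\in\mathcal{P}(L,\Lambda)$, and we also denote it by $u_P$. Uniqueness further gives $u_{P-t}(\cdot)=u_P(\cdot+t)$.

\begin{proposition}\label{prop:u}
Let $P=\{s_j\}$ and $\hat P=\{\hat s_j\}$ belong to $\mathcal{P}(L,\Lambda)$.
\begin{enumerate}
\item For all $t$, we have $|u_P(t)-\chi(1)\sum_j\sech^2(t-s_j)|\le C\eta$.
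\item If $|s_0|,|\hat s_0|\le\Lambda L$, then $|u_P(0)-u_{\hat P}(0)|\le C_L\sup_je^{-|j|}|s_j-\hat s_j|$, where $C_L$ may depend on $L$.
\item If $P\ne\hat P$, then $u_P-u_{\hat P}$ has no zeros on some closed interval of length $1/5$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:field} and~\eqref{eq:xi} give $u_P=\chi(1)\sum_j\sech^2q_j+O(\eta)$. Item (1) now follows from~\eqref{eq:drift}.

For the other items we compare the two solutions, marking the second one with hats. Let $\rho_j\ge|s_j-\hat s_j|$ satisfy $\inf_j\rho_j>0$ and $\rho_k\le e^{|j-k|}\rho_j$. Then $w_j(t)=\rho_je^{|t-s_j|/L}$ is a weight for each $t$. The numbers
\[A=\sup_{j,t}\frac{|q_j-\hat q_j|}{w_j},\qquad B=\sup_{j,t}\frac{|\kappa_j-\hat\kappa_j|}{w_j}\]
are finite by~\eqref{eq:drift} and~\eqref{eq:inactive}. At time $s_j$, estimate~\eqref{eq:drift} gives
\[q_j-\hat q_j=\hat s_j-s_j+O(\eta\rho_j),\qquad\kappa_j-\hat\kappa_j=O(\eta^2\rho_j).\]
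Integrating from $s_j$ and applying Lemma~\ref{lem:field}, we obtain
\[A\le2+CL(B+\eta A),\qquad B\le C\eta^2+CL\eta(A+B).\]
Hence $A\le3$ and $B\le CL\eta$. Substituting these bounds into the same integrals,
\begin{equation}\label{eq:compare}
q_j-\hat q_j=\hat s_j-s_j+O(L^2\eta w_j),\qquad\kappa_j-\hat\kappa_j=O(L\eta w_j).
\end{equation}
Since $\log\sech$ is $1$-Lipschitz, we also have $|\xi_j-\hat\xi_j|\le Cw_j(\xi_j+\hat\xi_j)$. Write
\[u_P-u_{\hat P}=\langle(\chi(K)-\chi(\hat K))\xi,\xi\rangle+\langle\chi(\hat K)(\xi-\hat\xi),\xi+\hat\xi\rangle.\]
With $S=\sum_jw_j(\xi_j+\hat\xi_j)$, Lemma~\ref{lem:field} yields
\begin{equation}\label{eq:difference}
u_P-u_{\hat P}=\chi(1)\sum_j(\xi_j^2-\hat\xi_j^2)+O(L\eta S)=O(S).
\end{equation}

For (2), let $\epsilon$ be the supremum in the statement. We may assume that $\epsilon>0$, and take $\rho_j=\epsilon e^{|j|}$. At $t=0$ we have $w_j\le C\epsilon e^{(\Lambda+1)|j|}$ and $\xi_j+\hat\xi_j\le C_Le^{-L|j|/2}$. So $S\le C_L\epsilon$.

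For (3), suppose first that a point $p$ of one set is at distance more than $1$ from the other set. By (1), on $[p-0.1,p+0.1]$ one of the functions exceeds $0.9\chi(1)$ and the other is below $0.6\chi(1)$.

Otherwise we can index the sets so that $\rho=\sup_j|s_j-\hat s_j|$ lies in $(0,1]$. Take all $\rho_j$ equal to $\rho$, choose $j$ with $|s_j-\hat s_j|>\rho/2$, and let $t\in[s_j+3,s_j+4]$. By~\eqref{eq:xi}, $S\le C\rho$, and the indices other than $j$ contribute $O(\eta\rho)$ to the sum in~\eqref{eq:difference}. Using~\eqref{eq:compare} for the remaining index, we get
\[u_P(t)-u_{\hat P}(t)=\chi(1)(\sech^2q_j-\sech^2\hat q_j)+O(L\eta\rho).\]
Here $q_j,\hat q_j\in[1,6]$, and $|q_j-\hat q_j|\ge\rho/3$ by~\eqref{eq:compare}. The derivative of $\sech^2$ is bounded away from zero on $[1,6]$. For large $L$ the main term therefore dominates the error.
\end{proof}

\section{Separating Reflectionless Operators}\label{sec:proofs}

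We use one standard consequence of subordinacy theory. Consider a Schr\"odinger operator on $\R$ with bounded potential, or a bounded Jacobi matrix on $\Z$ with off-diagonal entries bounded away from zero. If all solutions of the eigenvalue equation are bounded at every energy of an open interval, then that interval lies in the spectrum, and the spectrum there is purely absolutely continuous of multiplicity two. See \cite{gilbert,simon} and \cite[Ch.~3]{teschl}.

\begin{proof}[Proof of Theorem~\ref{thm:wells}]
Take $\varphi(z)=\chi(z)=z$ and set $V_P=-2u_P$. This is non-positive, since $K$ and $\xi$ have positive entries. The map is equivariant. Proposition~\ref{prop:u}(1) gives the stated estimate. Item (2), together with equivariance, gives continuity, and item (3) gives injectivity.

Let $V^n$ be defined in the same way from the finite schedule $(s_j)_{|j|\le n}$. By Lemma~\ref{lem:inactive} and the identity $\xi=\sqrt2\,\psi$, it is a potential of the form considered in Lemma~\ref{lem:solutions}(1). Fix $k>0$, and let $y^n$ be the solution provided by that lemma. The potentials $V^n$ are uniformly bounded and converge pointwise to $V_P$. Since $|y^n|\le1$, the first two derivatives of $y^n$ are uniformly bounded as well. A subsequence converges locally in $C^1$ to a solution of $-y''+V_Py=k^2y$ with $|y|\le1$ and $\operatorname{Im}(\bar yy')=k$. Thus $y$ and $\bar y$ form a basis of bounded solutions.
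\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:wells} with $\Lambda=2$ and with $L$ so large that $|V_P|\le3$ for all $P$. Choose $\beta>0$ with $3\beta^2\le\epsilon$, and apply Lemma~\ref{lem:cross} with $\ell=L/\beta$. Define
\[f(x)=\beta^2V_{\beta P(x)}(0).\]
This function is Borel, and equivariance gives $V_x(t)=\beta^2V_{\beta P(x)}(\beta t)$. The potential $V_x$ determines $P(x)$, and $P(x)$ determines $x$. The rescaling preserves boundedness of all solutions at positive energies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jacobi}]
Choose $\alpha\ge20$ with $2/(\alpha^2-1)\le\epsilon$, and put $h=\frac12\log\frac{\alpha+1}{\alpha-1}<1/10$. Apply Section~\ref{sec:crossing} with $\Lambda=2$ and
\[\varphi(z)=\frac1{2h}\log\frac{\alpha+z}{\alpha-z},\qquad\chi(z)=\frac z{\alpha^2-z^2}.\]
For $P\in\mathcal{P}(L,2)$, set
\[g_n(P)=1+u_P(nh),\qquad a_n(P)=\sqrt{g_n(P)g_{n+1}(P)}.\]
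For finite schedules, $\chi(K)$ is positive definite, so in the limit $u_P\ge0$. Together with Proposition~\ref{prop:u}(1), this gives $1\le g_n\le1+\epsilon$ for large $L$.

The sequence $(a_n(P))_n$ determines $P$. Indeed, if $P\ne\hat P$, the interval of Proposition~\ref{prop:u}(3) contains two consecutive points $nh$ and $(n+1)h$. The difference $u_P-u_{\hat P}$ has the same strict sign at both, so $a_n(P)\ne a_n(\hat P)$.

For finite schedules, $g_n$ is the sequence of Lemma~\ref{lem:solutions}(2). Passing to a limit as before, we see that all solutions of
\[y_{n+1}+y_{n-1}=Eg_n^{-1}y_n\]
are bounded when $0<E<2$. Multiplying by $(-1)^n$ covers $-2<E<0$, and the case $E=0$ is immediate. The substitution $y_n=\sqrt{g_n}\,\tilde y_n$ turns this equation into $a_n\tilde y_{n+1}+a_{n-1}\tilde y_{n-1}=E\tilde y_n$. So the Jacobi matrix with coefficients $a_n(P)$ has the required spectrum.

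Finally, apply Lemma~\ref{lem:cross} with $\ell=L/h$ to the suspension of $T$ under the constant roof $1$, which is a free flow. Identify $X$ with the base and put $a(x)=a_0(hP(x))$. Then $a(T^nx)=a_n(hP(x))$, and this sequence determines $x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
An injective equivariant Borel map carries an invariant measure to an isomorphic one. The first assertion thus follows from Theorem~\ref{thm:main}.

For the second, let $P$ be the stationary renewal process with gaps uniform on $[L,2L]$, and take $V=V_P$. The waiting time until the next point of $P$ is a Markov process. From any initial value, its law at time $5L$ has a density on $[0,L)$ that is bounded below by a positive constant. This is because the renewal density is continuous and positive on $[3L,6L]$. By Doeblin's theorem, there is $c>0$ with the following property: any bounded function of $P\cap(-\infty,t/3]$ and any bounded function of $P\cap[2t/3,\infty)$ have covariance at most $Ce^{-ct}$ times the product of their suprema. In particular $P$, and hence $V$, is mixing.

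Let $t$ be large. If two sets in $\mathcal{P}(L,2)$ agree on $[-t/3,t/3]$, they can be indexed so that $|s_0|\le L$ and $|s_j-\hat s_j|\le L\max\{|j|-m,0\}$, with $m\ge t/(6L)-2$. By Proposition~\ref{prop:u}(2), $V(0)$ is therefore within $C_Le^{-t/(6L)}$ of a bounded function of $P\cap[-t/3,t/3]$. Likewise, $V(t)$ is that close to a bounded function of $P\cap[2t/3,4t/3]$. Exponential decay of the covariance follows.
\end{proof}

Our Jacobi matrices have variable off-diagonal entries, and the method does not cover discrete Schr\"odinger operators. There is a known obstacle in that setting. Avila, Damanik and Zhang~\cite{adz} consider non-constant H\"older potentials over a subshift of finite type with a fixed point, equipped with a fully supported ergodic measure with local product structure. They prove that the Lyapunov exponent is positive outside a discrete set of energies. Their theorem does not address general measurable potentials.

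\begin{question}
Is every aperiodic ergodic transformation isomorphic to a bounded stationary sequence $(V_n)$ for which the operator $y\mapsto y_{n+1}+y_{n-1}+V_ny_n$ has some absolutely continuous spectrum?
\end{question}

\begin{remark}
There is no conflict with Kotani's determinism theorem. Uniformly bounded limits of Kay--Moses potentials are real-analytic~\cite{marchenko}, so the past of $V_P$ does determine its future, even when the gaps of $P$ are independent. The future wells are recorded in their exponentially small tails. The operators of Theorem~\ref{thm:main} also have negative spectrum, created by the wells, and we make no claim about its type.
\end{remark}

\end{document}
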